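\documentclass[a4paper,11pt]{article}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Theorem}[definition]{Theorem}
\newtheorem{Proposition}[definition]{Proposition}
\newtheorem{Lemma}[definition]{Lemma}
\newtheorem{Corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\CH}{\mathcal{CH}}
\newcommand{\pr}{\mathrm{pr}}

\title{A cone comparison approach to $C^0$-inextendibility\\ in spherically symmetric collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a globally hyperbolic, spherically symmetric space-time obeying the dominant
energy condition has no extension with continuous metric through a singularity at which the
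area radius tends to zero. No symmetry is required of the extension. It follows that strong
cosmic censorship holds in its $C^0$-formulation for Christodoulou's model of scalar field
collapse.
\end{abstract}

\section{Introduction}

The strong cosmic censorship conjecture asserts that the maximal globally hyperbolic
development of generic initial data cannot be extended. Its content depends on the regularity
demanded of an extension. Blow-up of a curvature scalar excludes $C^2$-metrics, but the field
equations make sense well below that class. The strongest of the usual versions, the
$C^0$-formulation, excludes every extension with a continuous metric (see \cite{C99b,DL}). It
fails near charged and near rotating black holes, whose Cauchy horizons are $C^0$-stable
(\cite{D14,DL}). It is nevertheless expected that no continuous extension exists where a
collapsing body is crushed to zero size.

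The basic test case is the spherically symmetric collapse of a massless scalar field.
Christodoulou showed in \cite{C91,C93,C99} that a generic solution either stays regular or forms
a black hole on whose future boundary the area radius $r$ vanishes. This is an evident
obstruction to extensions that respect the warped product form of the metric. A continuous
extension, however, satisfies no equation that would force it to inherit the symmetry, and its
charts may be arbitrarily boosted relative to the symmetry orbits. To our knowledge it has
remained open whether these space-times are $C^0$-inextendible.

Even for the Schwarzschild solution the question was settled only by Sbierski
(\cite{S18,S18b}). Timelike complete space-times are $C^0$-inextendible by \cite{GLS,MS}, and
cosmological models are studied, e.g., in \cite{GL,S23}. For black holes, Sbierski's result has
recently been extended to classes of warped products by Mosani \cite{Mo} and Gunara \cite{Gu},
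and to a class of Vaidya space-times by Mosani, S\"amann and Solanki \cite{MSS}. These results
concern metrics of a special form. For general dynamical solutions with a wide range of matter
models, Kommemi \cite[Th.\ 1.1]{K} proved that a $C^2$-extension can only occur through a Cauchy
horizon. Cameron and Sbierski \cite{CS} treat weak null singularities in Sobolev regularity,
for symmetric extensions.

In this paper we show that the vanishing of $r$ is by itself an obstruction to all continuous
extensions, whatever the matter, provided that the dominant energy condition holds. No
asymptotics at the singularity are assumed, and the singularity may be spacelike, null or
central. We consider globally hyperbolic metrics
\begin{equation}\label{metric}
 g=-\Omega^2(u,v)\,du\,dv+r^2(u,v)\,g_{S^k},\qquad k\ge2,
\end{equation}
with or without a regular centre. The precise setting is given in Def.\ \ref{sph}, \ref{ext}
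and \ref{dec}. It requires only $\Omega\in C^0$ and $r\in C^1$ away from the centre, and it
allows a cosmological constant of either sign.

\begin{Theorem}\label{local}
Let $(M,g)$ be a spherically symmetric space-time satisfying the radial dominant energy
condition. Let $O\subseteq M$ be open, and suppose that $r\to0$ along every future inextendible
timelike curve starting in $O$. If $\tilde M$ is any $C^0$-extension of $M$, then no future
directed causal curve in $O$ has a future endpoint in $\tilde M\setminus M$.
\end{Theorem}

For the global statement we call the radial null curves $u=\mathrm{const}$ and
$v=\mathrm{const}$ outgoing and ingoing \emph{rays}. Limits along a ray refer to its future
end. In particular, $r\to0$ along an ingoing ray that reaches the centre.

\begin{Theorem}\label{global}
Let $(M,g)$ be a spherically symmetric space-time satisfying the radial dominant energy
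condition. Suppose that
\begin{itemize}
\item[(N)] $\partial_ur\le0$, and
\item[(C)] every ray along which $r$ does not tend to $0$ is a limit of rays of the same family
along which $r\to\infty$.
\end{itemize}
Then $(M,g)$ is future $C^0$-inextendible.
\end{Theorem}

Condition (N) is the usual absence of anti-trapped spheres. Condition (C) allows null infinity
and an event horizon, but no Cauchy horizon of positive radius. Together with Christodoulou's
description of generic solutions, recalled in Section \ref{scc}, this gives the
$C^0$-formulation of strong cosmic censorship in his model.

\begin{Theorem}\label{censorship}
For all data in Christodoulou's class of absolutely continuous, spherically symmetric initial
data for the Einstein-scalar field equations, apart from his exceptional set of positive
codimension, the maximal future development is future $C^0$-inextendible.
\end{Theorem}

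We also obtain Kommemi's theorem with $C^0$ in place of $C^2$ (Cor.\ \ref{kommemi}).

\medskip\noindent
Our starting point is the idea, introduced by Chru\'sciel and Grant \cite{CG} and developed by
Kunzinger, Steinbauer, Stojkovi\'c and Vickers \cite{KSSV}, of controlling a rough metric by
smooth metrics whose light cones lie inside and outside its own. We apply it to the unknown
metric of the extension, and one pair of flat comparison metrics turns out to be enough. The
inner metric provides a family of positive measure of straight timelike lines that leave $M$.
The outer metric confines causal homotopies to a chart and provides a bounded time function
there. This much is also present in Sbierski's work, and Lemmas \ref{confine} and \ref{lines}
are variants of \cite[Lemma 2.12]{S22} and \cite[Prop.\ 2.2]{S18b}.

The argument then takes two new steps. First, the proofs in \cite{S18,S23} use future
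one-connectedness, which a general metric \eqref{metric} need not have. We show that near the
end of almost every line the chart nevertheless contains whole radial rectangles. Second, we use
these rectangles to bound the flux of the conserved null currents $r^{-k}\nabla u$ and
$r^{-k}\nabla v$ through the chart. In the manner of the length-area method of conformal
geometry, this gives $\int r^{-k}(du+dv)<\infty$ along almost every line. The energy condition
forces a weighted form of this integral to diverge if $r\to0$.

\medskip\noindent
Section \ref{cones} sets up the cone comparison and proves the statement about rectangles
(Prop.\ \ref{rect}). Section \ref{inext} contains the flux estimate (Prop.\ \ref{flux}) and the
proofs of Th.\ \ref{local} and \ref{global}. In Section \ref{scc} we turn to specific matter
models.

\section{Cone comparison techniques}\label{cones}

A space-time is a connected, time-oriented Lorentzian manifold with a continuous metric. A
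future directed causal curve is a locally Lipschitz curve whose tangent is almost everywhere
future directed causal or zero. As in \cite{CG,KSSV}, $g_1\prec g_2$ means that every nonzero
$g_1$-causal vector is $g_2$-timelike.

For points $a$, $b$ of the $(u,v)$-plane we write $a\le b$, resp.\ $a\ll b$, if the weak, resp.\
strict, inequality holds in both coordinates, and we set $[a,b]:=\{z\mid a\le z\le b\}$. By $H$
we denote either $\R^2$ (no centre) or the half-plane $\{v\ge u\}$ (one centre), and by
$H^\circ$ its interior.

\begin{definition}\label{sph}
A space-time $(M,g)$ of dimension $k+2\ge4$ is called \emph{spherically symmetric} if there is a
continuous proper surjection $\pr=(u,v):M\to\cQ$ with the following properties.
\begin{itemize}
\item[(i)] $\cQ$ is a bounded, connected, relatively open subset of $H$, and
$[a,b]\cap H\subseteq\cQ$ for all $a,b\in\cQ$.
\item[(ii)] The part of $M$ over $Q:=\cQ\cap H^\circ$ is $Q\times S^k$, and there $g$ has the
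form \eqref{metric} with $\Omega,r>0$. The rest of $M$, the centre $\Gamma$, is empty or a
$C^1$-curve. We set $r=0$ on $\Gamma$.
\item[(iii)] $u$ and $v$ are non-decreasing along future directed causal curves.
\end{itemize}
\end{definition}

Thus $\cQ$ is a Penrose diagram, and global hyperbolicity is built into the definition: all
future directed causal curves from $q$ to $q'$ lie in the compact set
\begin{equation}\label{diamond}
 \pr^{-1}\big([\pr(q),\pr(q')]\cap H\big).
\end{equation}
Developments of spherically symmetric data with one or two ends have this form (cf.\ \cite{K}),
once the initial hypersurface is removed and $u$ is relabelled so that the centre is $u=v$. We
shall often use that, by (i),
\begin{equation}\label{convex}
 [a,b]\cap Q=[a,b]\cap H^\circ\qquad(a,b\in Q).
\end{equation}
In particular this set is convex, and each ray is an open segment.

\begin{definition}\label{ext}
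A \emph{$C^0$-extension} of $(M,g)$ is an isometric $C^1$-embedding of $M$ onto a proper open
subset of a connected Lorentzian manifold $(\tilde M,\tilde g)$ with continuous metric. We
identify $M$ with its image. The \emph{future boundary} $\partial^+M$ consists of the points of
$\tilde M\setminus M$ that are future endpoints of future directed causal curves in $M$. We call
$M$ \emph{future $C^0$-inextendible} if $\partial^+M=\emptyset$ in every $C^0$-extension.
\end{definition}

This set contains the future boundary of \cite{GL,S23}, which is defined by timelike curves. Our
results therefore hold for that notion as well.

\begin{remark}\label{chart}
Suppose that $\sigma$ is a future directed causal curve in $M$ with endpoint
$p\in\partial^+M$. Choose a chart $(U,x)$ of $\tilde M$, $x=(x^0,y)\in\R\times\R^{k+1}$, centred
at $p$, in which $\tilde g_p$ is the Minkowski metric. After shrinking $U$ we have, as in the
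cylindrical neighbourhoods of \cite{CG,KSSV},
\begin{equation}\label{sandwich}
 \check g:=-\tfrac14(dx^0)^2+|dy|^2\ \prec\ \tilde g\ \prec\ \hat g:=-4(dx^0)^2+|dy|^2
 \qquad\text{on }U.
\end{equation}
These relations are invariant under dilations of the chart and under $x^0\mapsto-x^0$. Setting
\[
 Z_\rho:=\{|x^0|\le1,\ |y|\le\rho\},
\]
we may therefore assume that $Z_5$ is a compact subset of $U$, and that the timelike vector
field $\partial_0$ is future directed along a final segment of $\sigma$. We fix such a chart
whenever $\partial^+M\ne\emptyset$.
\end{remark}

We first use the outer metric.

\begin{Lemma}\label{confine}
\begin{itemize}
\item[(i)] Along any future directed causal curve in $M\cap U$ the function $x^0$ is monotone.
The lengths of all such curves in $M\cap Z_5$ are uniformly bounded.
\item[(ii)] Let $c_\lambda$ be a continuous family of compact future directed causal curves in
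$M$, where $\lambda$ ranges over an interval, and let all their endpoints lie in $Z_1$. If one
of the curves lies in $U$, then all of them lie in $Z_5$.
\end{itemize}
\end{Lemma}
\begin{proof}
(i) By connectedness, $\partial_0$ is either future directed along the whole curve or past
directed along the whole curve. As $\tilde g\prec\hat g$, it follows that $\dot x^0$ does not
change sign and that $|\dot y|\le2|\dot x^0|$. Since $\tilde g$ is bounded on $Z_5$, this also
bounds the length.

(ii) By these inequalities, $c_\lambda$ lies in $U$ if and only if it lies in $Z_5$. The first
condition is open in $\lambda$ and the second is closed.
\end{proof}

The inner metric produces many curves that leave $M$.

\begin{Lemma}\label{lines}
Let $O\subseteq M$ be an open set containing $\sigma$. Then there are a number $s_0$, an open
ball $D\subseteq\R^{k+1}$ and a lower semicontinuous function $f:D\to(s_0,1]$ such that for
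every $y\in D$
\[
 \gamma_y:[s_0,f(y))\to M,\qquad\gamma_y(s):=(s,y),
\]
is a future directed timelike curve that starts in $O\cap Z_1^\circ$ and whose endpoint
$(f(y),y)$ does not belong to $M$.
\end{Lemma}
\begin{proof}
Choose $q$ on $\sigma$ so late that from $q$ onwards $\sigma$ lies in the Euclidean ball
$B_0:=\{|x|<1/10\}$ and $\partial_0$ is future directed along it. Let $B\subseteq O\cap B_0$ be
a Euclidean ball around $q$. Choose $s_0$ and $D$ such that $\{s_0\}\times D$ lies in $B$ and in
the $\check g$-timelike past of $q$.

Let $y\in D$, and suppose that the closed segment from $q_0:=(s_0,y)$ to $q_1:=(1,y)$ lies in
$M$. Let $m:[0,1)\to M\cap B_0$ be the causal curve that runs straight from $q_0$ to $q$ and then
follows $\sigma$ towards $p$. Let $c_\lambda$ consist of $m|_{[0,\lambda]}$ followed by the
segment from $m(\lambda)$ to $q_1$, which is $\check g$-timelike. The set of $\lambda$ for which
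$c_\lambda$ lies in $M$ is open and contains $0$. For these $\lambda$ the curve $c_\lambda$ is
future directed causal from $q_0$ to $q_1$, so by \eqref{diamond} it lies in a fixed compact
subset of $M$. The set is therefore also closed, and all of $m$ lies in that compact subset.
This contradicts $p\notin M$.

Hence the segment has a first point $(f(y),y)$ outside $M$. The function $f$ is lower
semicontinuous because $M$ is open.
\end{proof}

The projection of $\Gamma\cap U$ to $\R^{k+1}$ is a null set. So the set $D'$ of those $y\in D$
for which $\gamma_y$ avoids the centre has full measure in $D$. For $y\in D'$ we write
\[
 \gamma_y(s)=(c(s),\omega(s))\in Q\times S^k,\qquad c(s)=(u(s),v(s)).
\]
This curve is $C^1$ and timelike, so $\dot u,\dot v>0$, and $c$ converges to some
$e=(u_*,v_*)\in H$. We have
\begin{equation}\label{enot}
 e\notin\cQ,
\end{equation}
for otherwise $\gamma_y$ would stay in a compact subset of $M$.

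The next result replaces future one-connectedness. Straightening the angular part of a curve is
a device taken from \cite{S18,S23}. Here we also move all of the angular motion into a fixed
initial segment, after which the rest of the curve can be deformed freely.

\begin{Proposition}\label{rect}
For each $y\in D'$ there is some $s_1\in(s_0,f(y))$ such that
\[
 \big([c(s_1),c(s)]\cap Q\big)\times\{\omega(s)\}\subseteq Z_5
 \qquad\text{for all }s\in(s_1,f(y)).
\]
\end{Proposition}
\begin{proof}
Let $d$ be the distance on the unit sphere and set
\[
 \ell(s):=\int_{s_0}^s\frac{\Omega}{r}\sqrt{\dot u\,\dot v}\,dt .
\]
A curve $t\mapsto(c(t),\vartheta(t))$ is causal precisely if $|\dot\vartheta|\le\dot\ell$. Since
$\gamma_y$ is timelike, $|\dot\omega|<\dot\ell$. Choose $s'>s_0$ so close to $s_0$ that
\begin{equation}\label{start}
 c([s_0,s'])\times\{\theta\mid d(\theta,\omega(s_0))\le2\ell(s')\}\subseteq Z_1,
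\end{equation}
and put $\delta:=\frac12\int_{s_0}^{s'}(\dot\ell-|\dot\omega|)\,dt$, so that
$0<\delta<\ell(s')$. As $k\ge2$, the image of $\omega$ is a null set in $S^k$. Hence there is a
point $\omega_0$ with $d(\omega_0,\omega(s_0))<\delta$ whose antipode is not in this image. The
minimising geodesic $\vartheta_s:[0,1]\to S^k$ from $\omega_0$ to $\omega(s)$ is then unique and
depends continuously on $s$. For $s\ge s'$ its length satisfies
\[
 d(\omega_0,\omega(s))\le\min\{\pi,\ \ell(s)-\delta\}.
\]
Whether or not $\ell$ is bounded, there is some $s_1\in(s',f(y))$ with
$\ell(s_1)\ge\min\{\pi,\sup\ell-\delta\}$. Setting $L_s:=\ell(\min\{s,s_1\})$ we obtain
$d(\omega_0,\omega(s))\le L_s$ for all $s\ge s'$. Therefore
\[
 \zeta_s(t):=\Big(c(t),\ \vartheta_s\big(\min\{1,\ell(t)/L_s\}\big)\Big),\qquad t\in[s_0,s],
\]
defines, for $s\in[s',f(y))$, a continuous family of future directed causal curves. Their
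endpoints $(c(s_0),\omega_0)$ and $\gamma_y(s)$ lie in $Z_1$, and $\zeta_{s'}$ lies in $Z_1$ by
\eqref{start}. By Lemma \ref{confine}, every $\zeta_s$ lies in $Z_5$.

Now fix $s>s_1$ and $b\in[c(s_1),c(s)]\cap Q$. On $[s_1,s]$ we have
$\zeta_s(t)=(c(t),\omega(s))$. Let $\bar c:[s_1,s]\to\R^2$ be a piecewise linear path from
$c(s_1)$ straight to $b$ and then straight to $c(s)$. For $\lambda\in[0,1]$ both components of
$(1-\lambda)c+\lambda\bar c$ are non-decreasing, and this path lies in $Q$ by \eqref{convex}.
Replacing $\zeta_s|_{[s_1,s]}$ by $((1-\lambda)c+\lambda\bar c,\omega(s))$ thus deforms $\zeta_s$
through causal curves with fixed endpoints. A second application of Lemma \ref{confine} gives
$(b,\omega(s))\in Z_5$.
\end{proof}

\begin{Corollary}\label{short}
For $y\in D'$, the lengths of the causal curves of $(Q,-\Omega^2du\,dv)$ that are contained in
$\{a\in Q\mid c(s_1)\le a\ll e\}$ are uniformly bounded.
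\end{Corollary}
\begin{proof}
Any compact piece of such a curve lies in $[c(s_1),c(s)]$ for some $s$. Its lift at the angle
$\omega(s)$ has the same length and lies in $Z_5$, so Lemma \ref{confine} (i) applies.
\end{proof}

\section{Inextendibility}\label{inext}

We keep the chart and the lines $\gamma_y$ of Section \ref{cones}. For $z\in Q$ let
\[
 P_z:=\big\{(a,\theta)\in Q\times S^k\ \big|\ z\ll a,\ \
 ([z,a]\cap Q)\times\{\theta\}\subseteq Z_5\big\}\subseteq Z_5 .
\]
This set is relatively closed in $\{a\in Q\mid z\ll a\}\times S^k$, hence Borel. Indeed, if
$a_j\to a$ and $b\in[z,a]\cap Q$, then the coordinatewise minima of $b$ and $a_j$ converge to $b$
and lie in $[z,a_j]\cap Q$ for large $j$. By Prop.\ \ref{rect},
\begin{equation}\label{eventually}
 \text{each $\gamma_y$, $y\in D'$, eventually lies in some $P_z$ with $z\in Q\cap\mathbb Q^2$:}
\end{equation}
it suffices to take $z$ close to $c(s)$ for some $s>s_1$.

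The following estimate is the core of the argument. It uses no field equation.

\begin{Proposition}\label{flux}
There is a constant $C$ such that for all $z\in Q$ and all Borel functions
$\alpha,\beta:\R\to[0,\infty]$,
\[
 \int_{D'}\int_{\{s\,\mid\,\gamma_y(s)\in P_z\}}
 \frac{\alpha(u)\,\dot u+\beta(v)\,\dot v}{r^k}\,ds\,dy
 \ \le\ C\big(\|\alpha\|_{L^1}+\|\beta\|_{L^1}\big).
\]
\end{Proposition}
\begin{proof}
By \eqref{sandwich} the covector $dx^0$ is timelike, so it is not orthogonal to any nonzero
causal covector. Since $Z_5$ is compact, there are constants $C_1$, $C_2$ such that on $Z_5$
\[
 |\xi(\partial_0)|\le C_1\,|\tilde g^{-1}(\xi,dx^0)|\quad\text{for all causal covectors $\xi$},
 \qquad ds\,dy\le C_2\,d\mathrm{vol}_{\tilde g}.
\]
We apply this to the null covector $\xi=du$, for which $\xi(\partial_0)=\dot u$. Regarding $x^0$
as a $C^1$-function of $(u,v,\theta)$, we obtain from \eqref{metric}
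\[
 g^{-1}(du,dx^0)=-2\,\Omega^{-2}\partial_vx^0,\qquad
 d\mathrm{vol}_g=\tfrac12\,\Omega^2r^k\,du\,dv\,d\theta .
\]
Both $\Omega$ and $r$ cancel, and the integral involving $\alpha$ is at most
\[
 C_1C_2\int_{P_z}\alpha(u)\,|\partial_vx^0|\,dv\,du\,d\theta .
\]
For fixed $(u,\theta)$, the set of $v$ with $(u,v,\theta)\in P_z$ is an interval, by
\eqref{convex} and the definition of $P_z$. It parametrises a null curve in $Z_5$, along which
$x^0$ is monotone by Lemma \ref{confine}. The integral of $|\partial_vx^0|$ over this interval
is therefore at most $2$. This gives the bound $2C_1C_2|S^k|\,\|\alpha\|_{L^1}$. The integral
involving $\beta$ is estimated in the same way.
\end{proof}

\begin{Corollary}\label{ae}
\begin{itemize}
\item[(i)] Let $\alpha,\beta\ge0$ be integrable Borel functions. Then for almost every $y$ the
function $r^{-k}(\alpha(u)\dot u+\beta(v)\dot v)$ is integrable on a final segment of
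$\gamma_y$.
\item[(ii)] Let $\bar u\in\R$. Then the set of $y$ for which $u_*=\bar u$ and $r\to0$ along
$\gamma_y$ is a null set. The same holds with $v$ in place of $u$.
\end{itemize}
\end{Corollary}
\begin{proof}
(i) follows from Prop.\ \ref{flux} and \eqref{eventually}.

(ii) Fix $z\in Q\cap\mathbb Q^2$. Let $I_j(y)$ be the inner integral in Prop.\ \ref{flux} for
$\alpha=j\,\mathbf 1_{[\bar u-1/j,\bar u]}$ and $\beta=0$. By Fatou's lemma,
$\liminf_jI_j(y)<\infty$ for almost every $y$. If $\gamma_y$ eventually lies in $P_z$ and
$u_*=\bar u$, then for large $j$ the number $I_j(y)$ is an average of $r^{-k}$ over the final
segment of $\gamma_y$ on which $u\ge\bar u-1/j$. If moreover $r\to0$, then $I_j(y)\to\infty$.
The claim now follows from \eqref{eventually}.
\end{proof}

Part (ii) deals with a single point or a null segment of the boundary of $\cQ$, and it needs no
energy condition. For the rest of the boundary we use the field equations. If $g$ is smooth and
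$\mathrm{Ric}-\frac12Rg+\Lambda g=T$, then
\begin{equation}\label{einstein}
\begin{gathered}
 \partial_u\big(\Omega^{-2}\partial_ur\big)=-\frac rk\,\Omega^{-2}T_{uu},\qquad
 \partial_v\big(\Omega^{-2}\partial_vr\big)=-\frac rk\,\Omega^{-2}T_{vv},\\
 \partial_u\partial_v(r^k)=r^kT_{uv}
 -\Big(\frac{k(k-1)}4\,r^{k-2}-\frac\Lambda2\,r^k\Big)\Omega^2 .
\end{gathered}
\end{equation}
The dominant energy condition gives $T_{uu},T_{vv},T_{uv}\ge0$. We keep only the following
consequences, which make sense in low regularity.

\begin{definition}\label{dec}
A spherically symmetric space-time satisfies the \emph{radial dominant energy condition} if
$r\in C^1(Q)$ and
\begin{itemize}
\item[(E1)] $\Omega^{-2}\partial_ur$ is non-increasing in $u$, and $\Omega^{-2}\partial_vr$ is
non-increasing in $v$;
\item[(E2)] $\partial_u\partial_v(r^k)\ge-F(r)\,\Omega^2$ on $Q$ in the sense of distributions,
for some continuous function $F:[0,\infty)\to[0,\infty)$.
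\end{itemize}
\end{definition}

We assume this condition for the remainder of the section.

\begin{Lemma}\label{weights}
Let $S=[u_0,u_1]\times\{v_0\}\subseteq Q$ be a segment on which $\partial_vr<0$, and set
$R_S:=Q\cap([u_0,u_1]\times[v_0,\infty))$. Then there are integrable Borel functions
$\alpha,\beta\ge0$ such that
\[
 -\partial_u(r^k)\le\alpha(u)\quad\text{and}\quad-\partial_v(r^k)\le\beta(v)
 \qquad\text{on }R_S .
\]
\end{Lemma}
\begin{proof}
Since $S\subseteq H^\circ$, the whole strip $[u_0,u_1]\times[v_0,\infty)$ lies in $H^\circ$. So
by \eqref{convex}, $[(u_0,v_0),a]\subseteq R_S$ for every $a\in R_S$. By (E1) there is some
$\kappa>0$ with $\partial_vr\le-\kappa\,\Omega^2$ on $R_S$. Hence $r\le r_1:=\max_Sr$ on $R_S$,
and
\[
 \int\mathbf 1_{R_S}\Omega^2\,dv\le r_1/\kappa\qquad\text{for every }u\in[u_0,u_1].
\]
Let $F_1:=\max_{[0,r_1]}F$. The first derivatives of $r^k$ are continuous, so (E2) may be
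integrated along every ray. For $(u,v)\in R_S$ this gives
\begin{align*}
 -\partial_u(r^k)(u,v)&\le\max_S|\partial_u(r^k)|+F_1r_1/\kappa,\\
 -\partial_v(r^k)(u,v)&\le-\partial_v(r^k)(u_0,v)
 +F_1\int\big(\mathbf 1_{R_S}\Omega^2\big)(u',v)\,du' .
\end{align*}
Define $\alpha$ by the first right hand side on $[u_0,u_1]$, define $\beta$ by the second for
those $v$ with $(u_0,v)\in R_S$, and extend both by zero. Then $\alpha$ is integrable, and
$\|\beta\|_{L^1}\le r_1^k+F_1(u_1-u_0)r_1/\kappa$.
\end{proof}

\begin{Theorem}\label{main}
For almost every $y\in D$, the area radius does not tend to zero along $\gamma_y$.
\end{Theorem}
\begin{proof}
On the open interval $u(Q)$ define $V(u):=\sup\{v\mid(u,v)\in Q\}$. If $J\times\{\bar v\}$ is a
segment in $Q$, then $V$ is non-increasing on $J$ by \eqref{convex}. Thus $V$ is locally
non-increasing, hence non-increasing. Let $\mathcal U$ consist of $\sup u(Q)$ and the points of
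discontinuity of $V$. Let $\mathcal V$ be the set of values that $V$ takes more than once. Both
sets are countable.

We remove from $D'$ the null sets given by Cor.\ \ref{ae} (ii) for all $\bar u\in\mathcal U$ and
all $\bar v\in\mathcal V$. For each segment $S$ as in Lemma \ref{weights} with rational
endpoints, we also remove the null set given by Cor.\ \ref{ae} (i) for the corresponding
$\alpha$, $\beta$. Suppose that $r\to0$ along one of the remaining lines $\gamma_y$. Then
$u_*\notin\mathcal U$ and $v_*\notin\mathcal V$.

In particular $u_*\in u(Q)$ and $v_*\le\lim V(u(s))=V(u_*)$. If this inequality were strict,
there would be a point $b\in Q$ with $c(s_0)\le e\le b$, contradicting \eqref{enot}. So
$V(u_*)=v_*$, that is, the outgoing ray $u=u_*$ ends at $e$. We distinguish two cases.

Suppose first that $\partial_vr<0$ at some point of this ray. Near that point there is a segment
$S$ as in Lemma \ref{weights} with rational endpoints, $u_0<u_*<u_1$ and $v_0<v_*$. The curve
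$c$ eventually lies in $R_S$, where
\[
 -\frac{d}{ds}\log r^k\le\frac{\alpha(u)\,\dot u+\beta(v)\,\dot v}{r^k}.
\]
The right hand side is integrable on a final segment of $\gamma_y$. Hence $r$ is bounded away
from zero, a contradiction.

Otherwise $r$ is non-decreasing along the ray. Choose $v_0<v_*$ and $u_0<u_*$ such that
$[u_0,u_*]\times\{v_0\}\subseteq Q$. By \eqref{convex}, the rectangle
$R:=[u_0,u_*]\times[v_0,v_*)$ lies in $Q$, and $r$ has a positive lower bound on its side
$u=u_*$. Since $v_*\notin\mathcal V$ we have $V(u_0)>v_*$. So $\{u_0\}\times[v_0,v_*]$ is a
compact subset of $Q$, and $r$ has a positive lower bound on the side $u=u_0$ as well. By (E1),
$\partial_ur$ cannot pass from negative to positive values as $u$ increases. On each segment
$[u_0,u_*]\times\{v\}$ the minimum of $r$ is therefore attained at an endpoint. Thus
$\inf_Rr>0$. As $c$ eventually lies in $R$, this is again a contradiction.
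\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Suppose that a future directed causal curve in $O$ ends in $\tilde M\setminus M$. The curves
$\gamma_y$ of Lemma \ref{lines} start in $O$ and are future inextendible in $M$. So $r\to0$
along all of them, contradicting Th.\ \ref{main}.
\end{proof}

It remains to exclude extensions through null and timelike infinity. As in \cite{S18,GL}, the
obstruction there is the presence of arbitrarily long timelike curves. By Cor.\ \ref{short} it
suffices to find radial ones, and this requires no decay estimate.

\begin{Lemma}\label{long}
Let $R=[u_0,u_1]\times[v_1,v_*)\subseteq Q$ with $u_0<u_1$. Suppose that $\partial_ur\le0$ on
$R$ and that $r(u_1,v)\to\infty$ as $v\to v_*$. Then $R$ contains arbitrarily long timelike
curves.
\end{Lemma}
\begin{proof}
For every $u\in[u_0,u_1]$ we have $r(u,v)\ge r(u_1,v)\to\infty$. By (E1) it follows that
$0<\partial_vr\le A\,\Omega^2$ on $R$ for some constant $A$. Let $r_0>r(u_0,v_1)$ and $N>0$. The
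equation
\[
 r(u,w(u))=r_0+N(u-u_0)
\]
defines a $C^1$-function $w:[u_0,u_1]\to(v_1,v_*)$ with $\partial_vr\cdot w'=N-\partial_ur\ge N$.
Hence $\Omega^2w'\ge N/A$. The graph of $w$ is thus a timelike curve of length at least
$(u_1-u_0)\sqrt{N/A}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Suppose that $\partial^+M\ne\emptyset$ in some $C^0$-extension. By Th.\ \ref{main} there is some
$y\in D'$ such that $r\not\to0$ along $\gamma_y$. Write $c(s_1)=(u_0,v_0)$, with $s_1$ as in
Prop.\ \ref{rect}. For each $\bar u\in(u_0,u_*)$ and all sufficiently late $s$, the segment from
$(\bar u,v(s))$ to $c(s)$ lies in $Q$ by \eqref{convex}. Hence by (N)
\begin{equation}\label{mono}
 r(c(s))\le r(\bar u,v(s)).
\end{equation}

Suppose first that $(\bar u,v_*)\in Q$ for some $\bar u\in(u_0,u_*)$. By \eqref{enot}, the
ingoing ray $v=v_*$ lies in $\{u<u_*\}$. On this ray and on all nearby ingoing rays $r$ is
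eventually non-increasing, so (C) shows that $r\to0$ along it. By \eqref{mono},
$\limsup r(c(s))\le r(u,v_*)$ for each of its points with $u>u_0$. Thus $r\to0$ along
$\gamma_y$, a contradiction.

Hence every outgoing ray $u=\bar u\in(u_0,u_*)$ ends at $v=v_*$. By \eqref{mono}, $r$ tends to
zero along none of them. So by (C) there is some $u_1\in(u_0,u_*)$ with $r(u_1,v)\to\infty$ as
$v\to v_*$. Choose $v_1\in(v_0,v_*)$ with $(u_1,v_1)\in Q$. Then $[u_0,u_1]\times[v_1,v_*)$ lies
in $\{a\in Q\mid c(s_1)\le a\ll e\}$, and Lemma \ref{long} contradicts Cor.\ \ref{short}.
\end{proof}

\begin{remark}\label{twoends}
The proof uses (N) only to the future of $c(s_1)$. If $H=\R^2$, the roles of $u$ and $v$ can be
exchanged. It is then enough that for each $z\in Q$ one of $\partial_ur$, $\partial_vr$ is
non-positive throughout $\{a\in Q\mid a\ge z\}$. This is the form of (N) suited to data with two
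ends. It holds, e.g., to the future of the time-symmetric slice of the Kruskal space-time.
\end{remark}

\section{Consequences for cosmic censorship}\label{scc}

We now take $k=2$ and $\Lambda=0$, and begin with the Einstein-scalar field equations
$\mathrm{Ric}=2\,d\phi\otimes d\phi$. Christodoulou poses data on an outgoing light cone with
vertex on the centre, by prescribing $\partial_r(r\phi)$ as a function of $r$. Let $\mathcal A$
be the space of absolutely continuous functions of finite total variation on $[0,\infty)$. We
use the following results of \cite{C91,C93,C99}; see also the summaries in \cite{C99b} and
\cite[Sec.\ 1.4]{K}.

\begin{itemize}
\item[(a)] Each element of $\mathcal A$ has a maximal future development. Its part to the future
of the initial cone has the form described in Def.\ \ref{sph}, with a centre. On $Q$ the
function $r$ is $C^1$, $\partial_ur<0$, and \eqref{einstein} holds with
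$T_{uu}=2(\partial_u\phi)^2$, $T_{vv}=2(\partial_v\phi)^2$ and $T_{uv}=0$.
\item[(b)] There is an exceptional set $\mathcal E\subseteq\mathcal A$ of positive codimension:
each of its points lies on a line in $\mathcal A$ that contains no other point of $\mathcal E$.
For data outside $\mathcal E$ there are two alternatives. Either the development is complete,
every ingoing ray reaches the centre, and $r\to\infty$ along every outgoing ray. Or a black hole
forms. In that case $r\to\infty$ along the outgoing rays that precede the event horizon, while
the later outgoing rays, and the ingoing rays that miss the centre, end on a singular boundary
where $r\to0$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{censorship}]
By (a), conditions (E1), (E2) and (N) hold, with $F=\frac12$. For data outside $\mathcal E$,
both alternatives in (b) imply (C). So Th.\ \ref{global} applies.
\end{proof}

The genericity statement used here is Christodoulou's, and it refers to the class $\mathcal A$.
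We make no claim about genericity among smooth data. For every smooth solution, however, we can
say where an extension has to occur, and we may allow the field to have charge and mass.

Consider the maximal future development of smooth, spherically symmetric, asymptotically flat
data with one end and without anti-trapped spheres for the Einstein-Maxwell-Klein-Gordon system
with $\mathfrak m^2\ge0$. It satisfies the dominant energy condition and $\partial_ur<0$. By
\cite[Th.\ 1.1]{K}, the future boundary of its Penrose diagram contains null infinity
$\mathcal I^+$, an ingoing null segment at whose points outgoing rays end with $r\to\infty$. It
also contains two possibly empty null segments, the Cauchy horizons $\CH_\Gamma$ and
$\CH_{i^+}$, associated with the centre and with timelike infinity. At every future boundary
point outside $\overline{\mathcal I^+}\cup\CH_\Gamma\cup\CH_{i^+}$, the function $r$ extends
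continuously to zero. The following is statement VII.4 of that theorem, with $C^0$ in place of
$C^2$.

\begin{Corollary}\label{kommemi}
If such a development has a $C^0$-extension with $\partial^+M\ne\emptyset$, then there is a
timelike curve that ends on $\partial^+M$ and whose projection ends on
$\CH_\Gamma\cup\CH_{i^+}$. In particular, if both Cauchy horizons are empty then the development
is future $C^0$-inextendible.
\end{Corollary}
\begin{proof}
By Th.\ \ref{main} there is some $y\in D'$ with $r\not\to0$ along $\gamma_y$, so
$e\in\overline{\mathcal I^+}\cup\CH_\Gamma\cup\CH_{i^+}$. If $e\in\overline{\mathcal I^+}$, then
any outgoing ray $u=u_1$ with $u(s_1)<u_1<u_*$ ends on $\mathcal I^+$ at $v=v_*$. As at the end
of the proof of Th.\ \ref{global}, Lemma \ref{long} then contradicts Cor.\ \ref{short}.
\end{proof}

The same proof applies to all matter models that are strongly tame in the sense of \cite{K},
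since they obey the dominant energy condition and have the same boundary decomposition. For the
real massless scalar field $\CH_{i^+}$ is always empty (\cite[Sec.\ 1.4]{K}). A smooth solution
of that system is therefore future $C^0$-inextendible unless it has a Cauchy horizon
$\CH_\Gamma$, as the naked singularities of \cite{C94} do in a rougher class. If Cauchy horizons
are present, Th.\ \ref{local} still excludes extensions through any open part of the boundary on
which $r=0$ and which is spacelike: one takes $O=\pr^{-1}(\{a\gg z\})$ with $z\in Q$ close to a
point of that part.

\begin{remark}
\begin{itemize}
\item[(i)] Def.\ \ref{dec} allows the matter variables to jump. For the Oppenheimer-Snyder
collapse of a dust ball from rest (cf.\ \cite{OS}), the junction conditions give
$\Omega\in C^0$ and $r\in C^1$, and (N) and (C) can be read off from the Penrose diagram. This
space-time is thus future $C^0$-inextendible, including at the place where the surface of the
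star meets the singularity.
\item[(ii)] Condition (C) cannot be dropped. The two-ended charged black holes of \cite{D14}
satisfy the other hypotheses, in the form of Rem.\ \ref{twoends}, and they are continuously
extendible.
\item[(iii)] Th.\ \ref{main} fails if the spheres are replaced by planes. The metric
$-du\,dv+v^2|d\theta|^2$ on $\{v<0\}\times\R^k$ satisfies (E1) and (E2) with $r=-v$. In the
coordinates $(u+v|\theta|^2,\,v,\,v\theta)$ it is a half-space of Minkowski space, and $r\to0$ on
its whole boundary. In the spherical case this is prevented by the finiteness of $|S^k|$ in the
proof of Prop.\ \ref{flux}.
\end{itemize}
\end{remark}

\end{document}
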